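\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cC}{{\cal C}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cV}{{\cal V}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newenvironment{proof}{{\it Proof:\/}}{\hfill$\square$\vskip 0.08in}

\begin{document}
\centerline{\LARGE\bf On Skein Modules And Thurston Norm}
\vspace*{0.05in}
\centerline{\LARGE\bf Minimizing Surfaces}
\vspace*{0.3in}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section{Introduction}

Let $M$ be a closed oriented $3$-manifold. Przytycki and Sikora identified its
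Kauffman bracket skein module at $A=-1$ with the $Sl_2(\C)$-character ring of
$\pi_1(M)$, \cite{PS}. As Bullock observed, the theory of Culler and Shalen
\cite{CS} then implies that $M$ contains an incompressible surface whenever
this module is infinite dimensional (\cite{PS}, Corollary 7.5). The authors of
\cite{PS} asked for a purely topological explanation of this connection
between skeins and surfaces.

The effect of spheres and tori on skein modules has since been studied in
detail, see \cite{HP}, \cite{Ca}, \cite{BD1}, \cite{DKS2}. For surfaces of
higher genus no general mechanism was known, see \cite{Ka}. The module at
$A=-1$ gives little guidance. For {\it every} non-separating surface $F$,
compressible or not, the diagonal characters dual to $F$ show that links with
a bounded number of points on $F$ cannot span that module.

Away from roots of unity the situation is quite different. Let $K$ be either
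$\Q(A)$, or $\C$ with a chosen $A\ne 0$ which is not a root of unity. Let
$\cS(M)$ be the skein module with coefficients in $K$. For a closed connected
oriented surface $F\subset M$ put
$$w(F)=\min\{w:\ \cS(M)\mbox{ is spanned by links meeting $F$ in at most $w$
points}\}.$$
We call $F$ {\it antipodal} if the two push-offs of every curve $a\subset F$
satisfy $a^++a^-=0$ in $H_1(M\setminus F;\Q)$. This is a very special
condition. For a fiber it says that the monodromy acts on homology as $-1$.

\begin{theorem}\label{main}\ \\
Let $F\subset M$ be a closed connected oriented surface of genus $g\geq 2$.
\begin{enumerate}
\item Either $w(F)\leq 1$ or $w(F)=2g-2$.
\item If $g\geq 3$ and $w(F)=2g-2$, then $F$ is incompressible.
\item If $M$ is irreducible, and $F$ minimizes the Thurston norm in its
homology class and is not antipodal, then $w(F)=2g-2$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{knots}\ \\
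Let $M$ be the $0$-surgery on a knot in $S^3$ of genus $g\geq 2$. Then $2g-2$
is the smallest value greater than $1$ which $w$ takes on connected
non-separating surfaces in $M$.
\end{corollary}

Part (1) is an adjunction inequality for skein modules. It comes from a
relation over $\Z[A^{\pm1}]$: for $m\geq 2$, the element $A^{2(m-2g+2)}-1$ times
a link with $m$ points on $F$ is a combination of links with fewer points. For
$g=0$ this is the factor $A^{2m+4}-1$ of Hoste and Przytycki \cite{HP}. Part
(2) is a counterpart of Corollary 7.5 of \cite{PS} in which the skein module
certifies that a given surface is incompressible.

Part (3) is the main result. It says that the inequality is sharp, as the
adjunction inequalities of Floer theory are, \cite{OS}, \cite{KM}. It needs no
fibration, no sharpness of an Alexander polynomial, and no representation of
$\pi_1(M)$. To our knowledge the only comparable earlier work in genus at least
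two concerns $F\times S^1$, \cite{GM}, \cite{DW}.

We fall short of the full expected picture. Detcherry, Kalfagianni and Sikora
conjecture that the skein module over $\Z[A^{\pm1}]$ is finitely generated
exactly when $M$ is irreducible and non-Haken, \cite{DKS1}, \cite{DKS2}. We do
not prove this. We also expect (3) to hold for all incompressible surfaces, but
our method does not reach separating or antipodal ones.

The induction over closures of sutured manifolds is modelled on the one of
Kronheimer and Mrowka \cite{KM}, and the repeated spinning of surfaces resembles
Agol's \cite{Ag}. Their excision theorem has no known analogue for skein
modules. We replace it by a non-vanishing theorem for Dehn surgery, which rests
on the finiteness theorems of \cite{GJS}, \cite{BD2}, \cite{Be}.

The paper is arranged as follows.

In Section 2 we cut skein modules along a surface and show that their top layer
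is governed by braids. In Section 3 we prove the adjunction inequality, deduce
(1) and (2), and treat fibers. In Section 4 we show that the equality
$w(F)=2g-2$ can be transported back along a surgery on a curve in $F$. In
Section 5 we apply this along a sutured hierarchy, and in Section 6 we finish
the proof.

\section{Skein modules cut along a surface}

We keep the following conventions.
\begin{enumerate}
\item Manifolds are compact and oriented. Surfaces are oriented and properly
embedded, and links are framed and transverse to them.
\item Coefficients are in $K$ unless we say otherwise.
\item $\alpha\cdot\beta$ is the intersection number of homology classes on a
surface.
\item For a bimodule $\cT$ over an algebra $\cB$, we write $[\cB,\cT]$ for the
span of the elements $ey-ye$, where $e\in\cB$, $y\in\cT$.
\end{enumerate}

We use two finiteness theorems. For $K=\Q(A)$ they are due to \cite{GJS} and
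\cite{BD2} respectively. Both are proved for $K=\C$ in \cite{Be}.

\begin{fact}\label{finite}\ \\
(1) If $M$ is closed then $\cS(M)$ is finite dimensional.\\
(2) If $\partial X$ is a torus and $\lambda\subset\partial X$ is an essential
simple closed curve, then $\cS(X)\otimes_{K[\lambda]}K(\lambda)$ is finite
dimensional over $K(\lambda)$.
\end{fact}

\begin{definition}\ \\
Let $\Sigma$ be a connected surface. For each $m$ fix $m$ framed points in a
small disc in $\Sigma$. Let $\cC(m,m')$ be the skein module of tangles in
$\Sigma\times I$ with $m$ endpoints at the bottom and $m'$ at the top. Stacking
makes these modules into a category $\cC=\cC_\Sigma$. Let $J_m\subset\cC(m,m)$
be the ideal spanned by the morphisms which factor through fewer than $m$
points, and put $\cB_m(\Sigma)=\cC(m,m)/J_m$.
\end{definition}

Framed braids give invertible elements of $\cB_m(\Sigma)$. The {\it class} of a
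braid is the sum in $H_1(\Sigma)$ of the projections of its strands, oriented
upwards. The next lemma holds over $\Z[A^{\pm 1}]$ as well. The quotient of the
braid group appearing in (3) is the familiar Heisenberg group, see \cite{BPS}.

\begin{lemma}\label{braids}\ \\
Let $m\geq 1$.
\begin{enumerate}
\item A simple closed curve $\gamma\subset\Sigma$, together with $m$ vertical
strands, equals $v+v^{-1}$, where $v$ is $A^{\pm1}$ times a framed braid of
class $[\gamma]$.
\item $\cB_m(\Sigma)$ is spanned by framed braids.
\item If $m\geq 2$, or if $\Sigma$ is an annulus, every framed braid of class
$0$ is a scalar. Hence $\cB_m(\Sigma)$ is spanned by invertible elements
$e_\alpha$, one for each $\alpha\in H_1(\Sigma)$. For $m\geq2$ they satisfy
$e_\alpha e_\beta=q^{\alpha\cdot\beta}e_\beta e_\alpha$, where $q=A^{2}$ or
$q=A^{-2}$ depending on conventions.
\item Let $m\geq 2$. If $\Sigma$ is closed of genus $h$, then
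$A^{2m}=A^{\kappa h+\kappa'}$ in $\cB_m(\Sigma)$, for integers $\kappa,\kappa'$
independent of $m$ and $h$. If $\Sigma$ has two boundary curves
$\lambda_i=v_i+v_i^{-1}$, oriented as $\partial\Sigma$, then
$v_1v_2=a_0A^{\pm 2m}$, where the scalar $a_0$ and the sign do not depend on $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Move $\gamma$, within a horizontal level, next to one of the strands. Seen
from the side this is a crossing. Its two smoothings are braids in which the
strand travels around $\gamma$ in opposite directions. The reflection in the
level exchanges them, so they are mutually inverse.

(2) Project a tangle to $\Sigma$ and smooth all crossings. If an arc of the
resulting diagram returns to the end of $\Sigma\times I$ where it started, the
diagram lies in $J_m$. Otherwise its arcs form a braid, and its closed
components are removed by (1).

(3) Modulo $J_m$, a half twist of two strands equals $A^{\pm1}$ and a full twist
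of the framing equals $-A^{\pm3}$. The quotient of the framed braid group by the
normal closure of these twists is $H_1(\Sigma)$. Now let two different strands
travel along loops of classes $\alpha$ and $\beta$. The commutator of the two
braids is a product of conjugates of squares of half twists, one for each
intersection point of the loops, with the corresponding sign.

(4) Let the last strand travel around a disc containing the other $m-1$ points.
This braid equals $A^{\pm2(m-1)}$. Outside the disc its path is homotopic to a
product of commutators, one for each handle, followed by the boundary loops if
there are any. Each commutator contributes the same scalar $q^{\pm1}$. The
homotopy changes the framing by a number of full twists which does not depend on
$m$, and which is $\pm(2-2h)$ in the closed case.
\end{proof}

Note that if $\lambda_i=v_i+v_i^{-1}$ and $v_1v_2=a$ is a scalar, then
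\begin{equation}\label{quad}
\lambda_1^2+\lambda_2^2-(a+a^{-1})\lambda_1\lambda_2+(a-a^{-1})^2=0.
\end{equation}

Suppose that $\Sigma\subset X$, and let $Y$ be $X$ cut along $\Sigma$. Let
$Y(m,m')$ be the skein module of tangles in $Y$ with $m$ and $m'$ endpoints on
the two copies of $\Sigma$. These modules form a bimodule over $\cC_\Sigma$.
Putting isotopies in general position gives the standard gluing formula
(\cite{Wa}, \cite{GJS})
$$\cS(X)=\Big(\bigoplus_m Y(m,m)\Big)\Big/\big(fy-yf\big),$$
where $f$ and $y$ run over all morphisms and tangles for which both products are
defined. Fix $n$. Let $\cS_{<n}(X)$ be the span of the links with fewer than $n$
points on $\Sigma$. Let $\cT_Y$ be the quotient of $Y(n,n)$ by all products of a
morphism with a tangle which are joined along fewer than $n$ points. It is a
bimodule over $\cB_n(\Sigma)$.

\begin{lemma}\label{morita}\ \\
(1) If $\cB_m(\Sigma)=0$, then a link with $m$ points on $\Sigma$ is a
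combination of links with fewer points, which agree with it outside a collar of
$\Sigma$.\\
(2) If $\cB_m(\Sigma)=0$ for all $m>n$, then
$\cS(X)/\cS_{<n}(X)\simeq\cT_Y/[\cB_n(\Sigma),\cT_Y]$.
\end{lemma}

\begin{proof}
(1) holds because the identity $1_m$ lies in $J_m$. For (2), iterate this to
write $1_m=\sum a_ib_i$, where each term factors through at most $n$ points. For
$y\in Y(m,m)$ put $\rho(y)=\sum b_iya_i$, considered modulo the gluing relations
among at most $n$ points. If also $1_m=\sum a'_jb'_j$, then
$$\sum b_iya_i=\sum (b_ia'_j)(b'_jya_i)=\sum (b'_jya_i)(b_ia'_j)=\sum b'_jya'_j.$$
So $\rho$ is well defined, and the same calculation gives $\rho(fy)=\rho(yf)$.
Therefore the gluing formula remains true when only $m\leq n$ is allowed. Now
divide by the summands with $m<n$.
\end{proof}

This proof is formal. It applies to any quotient of $\cC_\Sigma$ through which
the bimodule factors, and after any extension of scalars.

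\section{The adjunction inequality}

The residue calculation in the next proof is of the kind used by Gilmer and
Masbaum in \cite{GM}.

\begin{proposition}\label{adj}\ \\
Let $F$ be a closed connected surface of genus $g$. For $m\geq2$ the element
$A^{2(m-2g+2)}-1$ annihilates $\cB_m(F)$, already over $\Z[A^{\pm1}]$. If
$g\geq2$ and $n=2g-2$, then the elements $e_\alpha$ form a basis of $\cB_n(F)$.
\end{proposition}

\begin{proof}
Assume first that $g\geq 2$ and $K=\Q(A)$. By Lemma \ref{braids}(4), $\cB_m(F)$
is non-zero for at most one $m\geq2$. We claim that $\cB_n(F)\neq0$.

Let $z_m\subset F\times S^1$ consist of $m$ parallel copies of the $S^1$ factor.
For $m\geq 2$ and $\alpha\neq0$, the closure of $e_\alpha$ lies in $\cS_{<m}$,
because conjugation multiplies $e_\alpha$ by a scalar other than $1$. If
$\cB_n(F)=0$, Lemma \ref{morita}(1) therefore expresses $z_n$ as a combination of
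multicurves $L\subset F\times\{1\}$ and of links $z_m$ with $m<n$ even.

To rule this out, evaluate the $SU(2)$ invariants $Z_r$ of \cite{BHMV} at
$A=e^{\pi i/2r}$. The Verlinde formula gives
$$Z_r(z_m)=(r/2)^{g-1}\sum_{j=1}^{r-1}\big(2\cos(\pi j/r)\big)^m
\sin(\pi j/r)^{2-2g},$$
$$Z_r(L)=(-1)^{\# L}(r/2)^{g-1}\sum\prod_V\sin(\pi j_V/r)^{\chi(V)}.$$
Here $V$ runs over the regions of $F\setminus L$, and the sum is over the
labelings $j_V\in\{1,\dots,r-1\}$ in which adjacent labels differ by $1$. Group
the labelings by their differences and put $y=e^{2\pi ij/r}$, where $j$ is the
smallest label. Each sum then becomes a finite sum of expressions $\sum' f(y)$.
In each of them $f\in\Q(A)(y)$ is independent of $r$ and has poles only in a set
$\{1,A^{-4},\dots,A^{-4d}\}$, and $y$ runs over the $r$-th roots of unity outside
this set. The residue theorem gives
$${\textstyle\sum'} f(y)=\frac r2\big(f(0)+f(\infty)\big)-\sum_{s=0}^d
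\mathop{\rm Res}_{t=0}\ \frac r2\coth\Big(\frac{rt}2\Big)f(A^{-4s}e^t)\,dt.$$
The residues are polynomials in $r^2$ over $\Q(A)$. For $L$, and for $z_m$ with
$m<n$, we have $f(0)=f(\infty)=0$. For $z_n$ both values are $(-4)^{g-1}$. Thus
$(r/2)^{1-g}Z_r$ is a polynomial in $r$ which has a linear term for $z_n$ and for
none of the other links. Since the exponential function is transcendental, a
non-zero element of $\Q(A)[r]$ cannot vanish at $(e^{\pi i/2r},r)$ for all large
$r$. This proves the claim.

The claim for $g=2$ and $g=3$ forces $\kappa=4$ and $\kappa'=-4$ in Lemma
\ref{braids}(4), which proves the first assertion for every $g$. In the non-zero
algebra $\cB_n(F)$ the $e_\alpha$ are eigenvectors of conjugation with distinct
characters, so they are independent over $\Q(A)$. Hence they form a basis over
$\Z[A^{\pm1}]$, and so over $K$.
\end{proof}

{\it Proof of Theorem \ref{main}(1) and (2):}
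By Proposition \ref{adj} and Lemma \ref{morita}(1), any number $m\geq2$ of
intersections with a closed connected surface of genus $h$ can be reduced, inside
a collar, unless $m=2h-2$. This gives (1).

Suppose that $g\geq3$ and that $F$ compresses to $F'$. Each component of $F'$, of
genus $h$ say, can be assumed to meet our links at most $\max(2h-2,1)$ times. So
the links with at most $2g-3$ points on $F'$ span $\cS(M)$. But $F$ is obtained
from $F'$ by adding a thin tube, and a link can be moved off the tube. Hence
$w(F)<2g-2$.
\hfill$\square$\vskip 0.08in

From now on $F$ is closed and connected of genus $g\geq2$, and we write $n=2g-2$
and $\cB=\cB_n(F)$. We say that $F$ is {\it detected} if $w(F)=n$. By Lemma
\ref{morita}(2) this is equivalent to $\cT_Y\neq[\cB,\cT_Y]$.

\begin{proposition}\label{fiber}\ \\
A fiber of a fibration of $M$ over $S^1$ is detected.
\end{proposition}

\begin{proof}
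Isotope the monodromy $h$ to fix the marked disc. We must show that the
coinvariants of $\cB$ under the maps $y\mapsto e_\alpha\, y\, h(e_\alpha)^{-1}$
are non-zero. These maps permute the lines $Ke_\gamma$, and the stabilizer of
each line is $\Lambda=\ker(h_*-1)\subset H_1(F)$. It is enough to find a line on
which $\Lambda$ acts trivially.

Let $e_\alpha$ be a framed braid of class $\alpha\in\Lambda$. The braid
$h(e_\alpha)e_\alpha^{-1}$ has class $0$. Write it as a product of conjugates of
half twists and framing twists, with exponent sums $a$ and $b$. Its value is
$A^a(-A^3)^b$. Its permutation is trivial, so $a$ is even. The parity of $b$ is
its class in the mod $2$ homology of the unit tangent bundle of $F$. By
\cite{Jo}, every class in $H_1(F;\Z_2)$ has a canonical lift to this group.
Hence $h$ fixes both lifts of $\alpha$, and $b$ is even.

Thus $h(e_\alpha)=q^{l(\alpha)}e_\alpha$ for a homomorphism $l:\Lambda\to\Z$.
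Since $\Lambda$ is a direct summand and the intersection form is unimodular,
$l(\alpha)=\alpha\cdot\gamma$ for some $\gamma$. Then $\Lambda$ acts trivially on
$e_\gamma$.
\end{proof}

\section{Surgery on a curve in the surface}

We begin with a simple case of the index theory of $q$-difference modules
(compare \cite{Sa}).

\begin{lemma}\label{index}\ \\
Let $\cN$ be a module over the algebra generated by $u^{\pm1},v^{\pm1}$ with
$uv=qvu$. Suppose that $\cN$ has finite rank over $K[v^{\pm1}]$ and that
$(u-1)\cN=\cN$. Then every element of $\cN$ is annihilated by a non-zero
polynomial in $u$.
\end{lemma}

\begin{proof}
Choose a finitely generated submodule $\cN_0$ of full rank. Then $\cN/\cN_0$ is
the direct sum of its primary components over $K[v^{\pm1}]$. Since $q$ is not a
root of unity, the powers of $u$ permute these components freely. So
$\cN/\cN_0$ is a free $K[u^{\pm1}]$-module. As $u-1$ is onto, $\cN=\cN_0$.

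The finiteness of the rank shows that each generator is annihilated by a non-zero
element of the algebra. Hence $V=K(u)\otimes_{K[u^{\pm1}]}\cN$ is finite
dimensional. Let $\Lambda\subset V$ be a $K[u^{\pm1}]$-lattice containing the
generators. The image $\overline\cN$ of $\cN$ in $V$ lies in $\sum_j v^j\Lambda$.
The lattices $\Lambda$ and $v\Lambda$ agree at all but finitely many primes.
Therefore $v^j\Lambda$ and $v^{j+1}\Lambda$ agree at the prime $(u-1)$ for all but
finitely many $j$. So the localization of $\overline\cN$ at $(u-1)$ is finitely
generated, and it vanishes by Nakayama's Lemma. Hence $V=0$.
\end{proof}

For a closed surface $\Sigma$ transverse to $F$, let $\Sigma+kF$ be the oriented
cut-and-paste sum of $\Sigma$ with $k$ parallel copies of $F$. It can be described
as follows. In a collar $F\times[0,1]$, write $\Sigma=f^{-1}(0)\times[0,1]$ for a
map $f:F\to\R/\Z$. There $\Sigma+kF$ is isotopic to the level set
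\begin{equation}\label{level}
\{(x,t):\ f(x)+kt=0\}.
\end{equation}

\begin{proposition}\label{surgery}\ \\
Each of the following conditions implies that $F$ is detected in $M$.
\begin{enumerate}
\item There is a closed surface $\Sigma\subset M$ such that $\Sigma+kF$ is
connected and detected for infinitely many $k$.
\item Let $M'$ be obtained from $M$ by a Dehn surgery on a non-separating curve
$c\subset F$, and let $F_0,F_1\subset M'$ be parallel copies of $F$ on the two
sides of $c$. There is a closed surface $\Sigma\subset M'$ such that the classes
$\tau_i=[\Sigma\cap F_i]\in H_1(F)$ satisfy $\tau_0\cdot\tau_1\neq0$, and
$\Sigma_k=\Sigma+kF_0+kF_1$ is connected and detected for infinitely many $k$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By Fact \ref{finite}(1), $\cS_{<n}(M)$ is spanned by finitely many links $L$
with $|L\cap F|<n$. For large $k$ each of them satisfies
$$|L\cap(\Sigma+kF)|=|L\cap\Sigma|+k|L\cap F|<-\chi(\Sigma)+kn=-\chi(\Sigma+kF).$$
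So they do not span $\cS(M)$.

(2) Let $X$ be the exterior of $c$, let $F_c=F\cap X$, and let
$\lambda\subset\partial X$ be the longitude given by $F$. The surfaces $F_0,F_1$
cut $X$ into $Y$, which is $M$ cut along $F$, and $W$, which is $F\times I$ minus
a neighborhood of $c$. We keep the marked disc away from $c$. Choose $\beta$ with
$\beta\cdot c=1$. The surface $\Sigma\cap W$ shows that $\tau_1-\tau_0$ is a
multiple of $[c]$. Since $\tau_0\cdot\tau_1\neq0$, we get
\begin{equation}\label{nonzero}
c\cdot\tau_0\neq0,\qquad \beta\cdot(\tau_1-\tau_0)\neq0.
\end{equation}

{\it Step 1: a functional which vanishes on half-spaces.}
Let $U\subset\cS(M')$ be spanned by the links which, for every sufficiently large
$k$, can be isotoped to meet $\Sigma_k$ in fewer than $-\chi(\Sigma_k)$ points.
Finitely many of them span $U$, so $U\neq\cS(M')$. Choose a non-zero functional
$\phi$ on $\cS(M')$ which vanishes on $U$.

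As in (1), a link with fewer than $2n$ points on $F_0\cup F_1$ lies in $U$. By
Proposition \ref{adj}, the links with at most $n$ points on each $F_i$ span
$\cS(M')$, and they can be pushed into $X$. Define $\cT_W$ in the same way as
$\cT_Y$. Then $\phi$ induces a non-zero pairing $\Phi(y,t)=\phi(y\cup t)$ on
$\cT_Y\times\cT_W$, which is balanced over $\cB$ along both $F_0$ and $F_1$.

Fix tangles $y,t$ and insert braids of classes $\alpha_0,\alpha_1$ in the collars
of $F_0,F_1$. For large $k$ these braids are positively transverse to the level
sets (\ref{level}). With the sign of $\alpha\cdot\tau$ chosen suitably, the
resulting link $L$ therefore satisfies
$$|L\cap\Sigma_k|+\chi(\Sigma_k)=|(y\cup t)\cap\Sigma|+\chi(\Sigma)
+\alpha_0\cdot\tau_0+\alpha_1\cdot\tau_1.$$
Consequently,
\begin{equation}\label{half}
\phi(L)=0\quad\mbox{whenever }\alpha_0\cdot\tau_0+\alpha_1\cdot\tau_1
\mbox{ is sufficiently negative.}
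\end{equation}

{\it Step 2: a module of finite rank.}
Let $\cB_c\subset\cB$ be spanned by the $e_\alpha$ with $\alpha\cdot c=0$. It is
the image of $\cB_n(F_c)$. Normalize $e_c$ so that the curve $c$ equals
$e_c+e_c^{-1}$. On $\cN=\cT_Y/[\cB_c,\cT_Y]$ define
$$u(y)=e_\beta\, y\, e_\beta^{-1},\qquad v(y)=e_c\,y.$$
Then $uv=qvu$ and $\cN/(u-1)\cN=\cT_Y/[\cB,\cT_Y]$. So we have to prove that
$u-1$ is not onto.

Let $\lambda_i=v_i+v_i^{-1}$ be the two boundary curves of $F_c$. They are equal in
$\cB$, where $v_1$ and $v_2$ have opposite classes. So $v_1v_2=1$ for $m=n$, and
Lemma \ref{braids}(4) gives $v_1v_2=A^{\pm2(m-n)}$ in $\cB_m(F_c)$. By
(\ref{quad}),
\begin{quote}
$(*)$ for $m>n$, once we set $\lambda_1=\lambda_2=\lambda$, a non-zero polynomial
in $\lambda$ annihilates $\cB_m(F_c)$.
\end{quote}
Cutting $X$ along $F_c$ gives $Y$ again. The curves $\lambda_i$ commute with all
morphisms of $\cC_{F_c}$, and both are isotopic in $X$ to the longitude $\lambda$.
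In the gluing formula for $\cS(X)$ we may thus set them equal, identify their left
and right actions, and extend scalars to $K(\lambda)$. By $(*)$, Lemma
\ref{morita}(2) now applies. It shows that $\cS(X)\otimes K(\lambda)$ maps onto
$\cN\otimes K(\lambda)$, where $\lambda$ acts on $\cN$ as $v+v^{-1}$. By Fact
\ref{finite}(2), $\cN$ has finite rank over $K[v^{\pm1}]$.

{\it Step 3: the functional is non-zero on $\cN$.}
Let ${\bf 1}\in\cT_W$ consist of $n$ vertical strands. It commutes with $\cB_c$, so
$\psi(y)=\Phi(y,{\bf 1})$ is a functional on $\cN$. Let $\cV=\cB\,{\bf 1}\,\cB
\subset\cT_W$, and let $c_0=e_c+e_c^{-1}$ act on $\cT_W$ from the side of $F_0$.
The commuting operators $\lambda$ and $c_0$ preserve $\cV$, since
$\lambda{\bf 1}=c_0{\bf 1}$.

Let $t$ be a tangle in $W$. By $(*)$ there is a non-zero polynomial $p$ such that
$p(\lambda)t$ is a combination of tangles with at most $n$ points on $F_c$. Each of
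these is a product of two tangles in $F\times I$, so $p(\lambda)t\in\cV$.

Next let $E\subset W$ be the vertical annulus joining $c_0$ to $\lambda$. For
$m\geq1$ its boundary curves satisfy an equation (\ref{quad}) in $\cB_m(E)$, and for
$m=0$ they are equal. By induction on $|t\cap E|$, the tangle $t$ is annihilated by
a polynomial in $\lambda,c_0$ which is monic in $c_0$. Hence the image of $t$ in
$\cT_W/\cV$ generates a finite dimensional $K[\lambda,c_0]$-module. It follows that
$p'(c_0)t\in\cV$ for some non-zero polynomial $p'$.

Suppose that $\psi=0$. Then $\Phi$ vanishes on $\cT_Y\times\cV$. So for any $y$ the
sequence $j\mapsto\Phi(y,e_c^jt)$, $j\in\Z$, satisfies a non-trivial linear
recurrence with constant coefficients. By (\ref{nonzero}) and (\ref{half}) it
vanishes on a half-line, hence everywhere. Thus $\Phi=0$, a contradiction.

{\it Step 4.}
Suppose that $u-1$ is onto. By Step 2 and Lemma \ref{index}, for every $y\in\cN$ the
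sequence $j\mapsto\psi(u^jy)$ satisfies a non-trivial linear recurrence with
constant coefficients. The operator $u^j$ inserts braids of opposite classes
$\pm j\beta$ at $F_0$ and $F_1$. By (\ref{nonzero}) and (\ref{half}) the sequence
vanishes on a half-line. Hence $\psi=0$, contrary to Step 3.
\end{proof}

\section{Closures of sutured manifolds}

We use Gabai's terminology, \cite{Ga1}. A sutured manifold is called
{\it balanced} if it has no closed components, its sutures are annuli,
$\chi(R_+)=\chi(R_-)$, and no component of $R_\pm$ is closed.

\begin{fact}\label{gabai}\ \\
(1) Let $F'\subset M$ be a closed surface whose components have genus at least
two. Then $M$ cut along $F'$ is taut if and only if $M$ is irreducible and $F'$ is
norm minimizing (\cite{Ga1}, \cite{Th}).\\
(2) Decomposition along product annuli with essential boundary preserves tautness
in both directions (\cite{Ga1}, Lemma 3.12).\\
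(3) A taut balanced sutured manifold has a sequence of decompositions, through
balanced manifolds, which ends with a product. The decomposing surfaces can be
chosen so that each of their boundary curves meets both $R_+$ and $R_-$
(\cite{Ga1}, Theorem 4.2, and \cite{Ju}, Lemma 4.5).
\end{fact}

\begin{lemma}\label{spiral}\ \\
Let $C_0,C_1\subset F$ be non-empty, homologous, oriented multicurves with connected
complements. Then there is a surface in $F\times I$ joining $C_0\times\{0\}$ to
$C_1\times\{1\}$ which decomposes $F\times I$ into a connected product.
\end{lemma}

\begin{proof}
Write $C_i=f_i^{-1}(0)$ for homotopic maps $f_i:F\to\R/\Z$. Lift them to real
functions $\tilde f_i$ on the corresponding infinite cyclic cover $\tilde F$, and
choose an integer $B>|\tilde f_0-\tilde f_1|$. For a large integer $N$, the function
$(1-t)\tilde f_0+t\tilde f_1+Nt$ increases with $t$ and descends to a map
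$F\times I\to\R/\Z$. Take the zero set of this map. The vertical segments give its
complement the structure of a product over
$$\{\tilde f_0<1,\ \tilde f_1>-N\}=
\{B-N<\tilde f_0<1\}\cup\{-N<\tilde f_1<1-B\}\subset\tilde F.$$
Each set on the right is a chain of consecutive lifts of the connected surface
$F\setminus C_i$, and the two sets overlap.
\end{proof}

\begin{definition}\ \\
Let $\Theta$ be a torus with one hole. A {\rm ladder of length $N$} for $F$ is an
embedding $\Theta\times[0,N]\subset M$ which meets $F$ exactly in the sheets
$\Theta_i=\Theta\times\{i\}$, $0\leq i\leq N$, all co-oriented by the second
coordinate.

We call $(M,F)$ a {\rm closure of length $N$} of a balanced sutured manifold $G$ if
$M$ cut along $F$ is $G\cup(P\times I)$, glued along the sutures, where $P$ is
connected, and if $F$ has a ladder of length $N$ whose pieces $\Theta\times[i-1,i]$
have the form $T_i\times I$ with $T_i\subset P$.

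We call $G$ {\rm good} if $F$ is detected for every sufficiently long closure
$(M,F)$ of $G$.
\end{definition}

\begin{lemma}\label{step}\ \\
Suppose that $M$ cut along $F$ is $Y=G\cup(P\times I)$, glued along the sutures,
where $P$ may be disconnected. Let $S=S_0\cup(\nu\times I)$ be a surface in $Y$,
where $S_0\subset G$ is a decomposing surface, possibly empty, and $\nu$ is a
$1$-manifold meeting every component of $P$. Assume that
\begin{enumerate}
\item the multicurves $C_0,C_1\subset F$ in which $S$ meets the two sides of $F$ have
connected complements of positive genus, and $[C_0]\cdot[C_1]=\pm1$;
\item $S_0$ decomposes $G$ into a good balanced manifold $G'$.
\end{enumerate}
Then $F$ is detected.
\end{lemma}

\begin{proof}
The class $[C_1]-[C_0]$ is primitive, so it is represented by a non-separating simple
closed curve $c$. A Dehn twist along $c$, of the appropriate sign, carries $[C_0]$ to
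$[C_1]$. Let $M'=Y\cup Z$, where $Z\simeq F\times I$ is glued in using this twist.
Then $M'$ is obtained from $M$ by a surgery on $c$, and $C_0,C_1$ are homologous in
$Z$. Complete $S$ to a closed surface $\Sigma\subset M'$ by the surface given by Lemma
\ref{spiral}.

Consider $\Sigma_k=\Sigma+kF_0+kF_1$ for $k\geq 1$. The $2k$ copies of $F$ cut $M'$
into pieces, and we decompose each piece along $\Sigma$. Every double curve creates
one suture on each side of the copy of $F$ containing it. The oriented sum joins
precisely these two sutures. Hence $M'$ cut along $\Sigma_k$ is obtained by gluing the
following manifolds along sutures:
\begin{itemize}
\item $G'\cup(P'\times I)$, where $P'$ is $P$ cut along $\nu$;
\item $2k-2$ connected products $(F\setminus C_i)\times I$;
\item the connected product obtained from $Z$.
\end{itemize}
The products of the last two kinds form a chain. Every component of $P'$ borders on
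$\nu$, and so is attached to this chain. Therefore $M'$ cut along $\Sigma_k$ is
$G'\cup(P''\times I)$ with $P''$ connected. In particular $\Sigma_k$ is connected.

A copy of $\Theta$ in $F\setminus C_0$, repeated in the $k$ copies of $F_0$, gives a
ladder of length $k-1$ in $P''\times I$. So $(M',\Sigma_k)$ is a closure of $G'$ of
length $k-1$, and $\Sigma_k$ is detected for all large $k$. Now apply Proposition
\ref{surgery}(2).
\end{proof}

\begin{proposition}\label{good}\ \\
Every taut balanced sutured manifold $G$ is good.
\end{proposition}

\begin{proof}
We use induction on the length of a hierarchy as in Fact \ref{gabai}(3). If $G$ is a
product then all its closures are fibered, and Proposition \ref{fiber} applies.

Otherwise let $S_0$ be the first surface of the hierarchy. It meets the sutures in
$2r$ vertical arcs, $r$ of each sign. Let $(M,F)$ be a closure of length at least
$r+4$. Join $T_2$ and $T_3$ by a band in $P$ to form a surface $P_1$ of genus two,
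disjoint from $T_1\cup T_4$. The surface $P\setminus(T_1\cup P_1\cup T_4)$ is connected
and has genus at least $r$. In a surface of positive genus any two boundary points can
be joined by a non-separating arc, and cutting along it lowers the genus by at most
one. So in this surface we can join the $2r$ signed points of $\partial P$ by $r$
disjoint oriented arcs with connected complement. These arcs, times $I$, extend $S_0$
to a surface in $Y$. Let $\theta$ be the intersection number of its two boundary
multicurves. Both multicurves miss $\Theta_1\cup\Theta_2\cup\Theta_3$.

Let $a,b$ be a symplectic basis of $H_1(\Theta)$, and let $a_i,b_i$ be its copy in
$\Theta_i$. For an integer $l$, choose a non-separating simple closed curve in $P_1$
whose class is $a$ in $T_2$ plus $lb$ in $T_3$. Let $\nu$ be the union of this curve
with the arcs. The curve adds $a_1+lb_2$ to one boundary multicurve and $a_2+lb_3$ to
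the other. So for $S=S_0\cup(\nu\times I)$ we have $[C_0]\cdot[C_1]=\theta\pm l$, and we
choose $l$ to make this equal to $1$.

The surface $P\setminus\nu$ is connected and contains $T_1$. Since $S_0$ meets
$R_\pm(G)$ in arcs only, every component of $R_\pm(G)\setminus S_0$ touches
$P\setminus\nu$. Thus $F\setminus C_i$ is connected and has positive genus. By Lemma
\ref{step} and the inductive hypothesis, $F$ is detected.
\end{proof}

\begin{corollary}\label{ladder}\ \\
If $M$ is irreducible, and $F$ is norm minimizing and has a ladder of length $2$, then
$F$ is detected.
\end{corollary}

\begin{proof}
Let $P=T_1\sqcup T_2$ be given by the ladder, and let $G$ be the complement of
$P\times I$ in $Y$. It is balanced, and it is taut by Fact \ref{gabai}. Hence it is
good. Take $S_0=\emptyset$, and let $\nu$ consist of the curve $a$ in $T_1$ and the
curve $b$ in $T_2$. The boundary multicurves are $a_0\cup b_1$ and $a_1\cup b_2$, and
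they satisfy the hypotheses of Lemma \ref{step}.
\end{proof}

\section{Norm minimizing surfaces}

{\it Proof of Theorem \ref{main}(3):}
Let $Y$ be $M$ cut along $F$. It is taut. A class $\sigma\in H_2(Y,\partial Y)$ meets
the two sides of $F$ in classes $\sigma_0,\sigma_1\in H_1(F)$, oriented so that
$\sigma$ extends to $M$ when $\sigma_0=\sigma_1$. By duality the pairs
$(\sigma_0,\sigma_1)$ span a rational space of dimension $2g$, on which
$\sigma_0\cdot\sigma_0'=\sigma_1\cdot\sigma_1'$. We claim that there is a class
$\sigma$ such that
$$\mbox{(i)}\ \ \sigma_0=\sigma_1\neq0\qquad\mbox{or}\qquad
\mbox{(ii)}\ \ \sigma_0\cdot\sigma_1\neq0.$$
If (i) never holds, the differences $\sigma_1'-\sigma_0'$ span $H_1(F;\Q)$. If (ii)
never holds, polarization gives $\sigma_0\cdot\sigma_1'=\sigma_1\cdot\sigma_0'$. If both
fail, then $(\sigma_0+\sigma_1)\cdot(\sigma_1'-\sigma_0')=0$ for all $\sigma,\sigma'$,
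so $\sigma_0+\sigma_1=0$ for all $\sigma$. This means that $F$ is antipodal, and the
claim follows.

We treat case (ii) first. Write $\sigma_1-\sigma_0=j[c]$, where $c$ is a non-separating
simple closed curve, and put $d=\sigma_0\cdot c=\sigma_1\cdot c\neq0$. Let $W$ and
$\lambda$ be as in Section 4, and let $\mu$ be the meridian of $c$. Extend $\sigma$ over
$W$ by $\sigma_0\times I$, punctured by $c$, together with $j$ annuli joining $c$ to
$F_1$. The boundary of the extension is $\pm d\mu\pm j\lambda$. Let $Z$ be the filling of
$W$ along this slope, and let $M'=Y\cup Z$. Then $\sigma$ extends to a class
$\sigma'\in H_2(M')$.

Two product annuli decompose $Z$ into $F_c\times I$ and a solid torus with two sutures of
slope $\lambda$. These sutures are not meridional, since $d\neq0$. By Fact \ref{gabai},
$Z$ is taut, $M'$ is irreducible, and $F_0\cup F_1$ is norm minimizing.

Let $x$ be the Thurston norm of $M'$ and let $\omega=[F_0]+[F_1]$. The norm is piecewise
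linear, \cite{Th}. So, after adding a multiple of $\omega$ to $\sigma'$, we have
$$x(\sigma'+k\omega)=x(\sigma')+k\,x(\omega)\quad\mbox{for all }k\geq0.$$
Represent $\sigma'$ by an incompressible norm minimizing surface $\Sigma^*$ without
spheres, which meets $F_0\cup F_1$ in essential curves only. All the sums
$\Sigma^*+kF_0+kF_1$ are then norm minimizing.

For large $k$, the isotopy class of the level set (\ref{level}) does not change if we
replace $f$ by a fixed homotopy $f_t$ from $f$ to itself which is homotopic to the
constant one. Indeed, the defining function remains increasing in $t$. We can take for
$f_{1/2}$ any map homotopic to $f$. Hence, replacing $\Sigma^*$ by one of the sums, we
may assume that it meets each $F_i$ in coherently oriented parallel copies of one
non-separating curve.

Let $\Sigma$ be a component of $\Sigma^*$ which meets $F_0$. Then
$[\Sigma\cap F_i]=t_i\sigma_i$ with $t_0>0$. The copies of $c$ on $F_0$ and $F_1$ are
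homologous in $W$, so $t_0d=t_1d$. Therefore
$[\Sigma\cap F_0]\cdot[\Sigma\cap F_1]\neq0$.

Consider $\Sigma_k=\Sigma+kF_0+kF_1$. Applying the triangle inequality to the remaining
components of $\Sigma^*$, we obtain
$$x([\Sigma]+k\omega)\geq-\chi(\Sigma)+k\,x(\omega)=-\chi(\Sigma_k).$$
So $\Sigma_k$ is norm minimizing. Let $k\geq3$ be divisible by the numbers of curves in
$\Sigma\cap F_0$ and in $\Sigma\cap F_1$. By (\ref{level}), $\Sigma_k$ arises from
$\Sigma$ by replacing each annulus in the two collars by a connected surface with the same
boundary. Hence $\Sigma_k$ is connected. Since $g\geq2$, there is a copy of $\Theta$ in
$F_0\setminus\Sigma$, and it gives a ladder of length $2$ for $\Sigma_k$. By Corollary
\ref{ladder}, $\Sigma_k$ is detected. By Proposition \ref{surgery}(2), so is $F$.

In case (i) no surgery is needed. Extend $\sigma$ to $\sigma'\in H_2(M)$ and repeat the
last four paragraphs in $M$, with $F$ in place of $F_0\cup F_1$. We obtain a surface
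$\Sigma$ such that, for infinitely many $k$, the surface $\Sigma+kF$ is connected and norm
minimizing and has a ladder of length $2$. Now use Corollary \ref{ladder} and Proposition
\ref{surgery}(1).
\hfill$\square$\vskip 0.08in

{\it Proof of Corollary \ref{knots}:}
By \cite{Ga3}, $M$ is irreducible and a capped off Seifert surface $F$ of minimal genus is
norm minimizing. Let $V$ be its Seifert matrix. If $F$ were antipodal we would have
$V+V^T=0$, and $V-V^T=2V$ could not be unimodular. Hence $w(F)=2g-2$. Any other connected
non-separating surface generates $H_2(M)$, so it has genus $g'\geq g$. By Theorem
\ref{main}(1), its value of $w$ is at most $1$ or equals $2g'-2$.
\hfill$\square$\vskip 0.08in

\end{document}
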